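# Surface dimension, tiles, and the Weyl–Berry conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the surface dimension $d$ of a self-similar tile in $\mathbb R^n$ governs the second term in the Weyl law for its Dirichlet Laplacian, whenever $d>n-1$. The second term is negative and has exact order $\lambda^{d/2}\ln^q\lambda$, where $q$ is determined by the volumes of the neighbourhoods of the tile. Its coefficient is asymptotically periodic in $\ln\lambda$, with at most countably many jumps. The proof rests on two general results. For a fractal boundary, the second term of the heat trace determines the second term of the eigenvalue counting function. For a tiling domain with a fractal boundary, Pólya's inequality holds with a second term of the sharp order. We also obtain two-term spectral asymptotics for the von Koch snowflake and for its non-arithmetic variants, where the coefficient is a positive constant.

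**Keywords:** *surface dimension, self-affine attractors, tiles, Dirichlet Laplacian, Weyl–Berry conjecture, Pólya's inequality, heat trace, von Koch snowflake*

**AMS subject classification:** 35P20, 28A80, 52C22, 40E05

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded open set, and let $N(\lambda)$ count the eigenvalues $\lambda_j<\lambda$ of its Dirichlet Laplacian. By Weyl's law, $N(\lambda)\sim\kappa|\Omega|\lambda^{n/2}$, where $\kappa$ is $(2\pi)^{-n}$ times the volume of the unit ball. For a smooth boundary, the expected next term is proportional to the surface area and to $\lambda^{(n-1)/2}$. Berry [Be] conjectured that a fractal boundary of dimension $d$ produces a term of order $\lambda^{d/2}$ instead. Brossard and Carmona [BC] showed that $d$ cannot be the Hausdorff dimension: it has to be measured by volumes of neighbourhoods. For attractors and tiles, such a dimension was studied and computed by Protasov [Pr].

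**Definition 1.** The *surface regularity* $\mathbf s$ of a compact set $G$ is the supremum of those $s$ for which $|G_\varepsilon\setminus G|=O(\varepsilon^s)$ as $\varepsilon\to0$. Here $G_\varepsilon$ is the $\varepsilon$-neighbourhood of $G$. The *surface dimension* is $d=n-\mathbf s$.

We study the remainders in Weyl's law and in the heat trace:
$$
R(\lambda)=\kappa|\Omega|\lambda^{n/2}-N(\lambda),\qquad
Z(t)=\frac{|\Omega|}{(4\pi t)^{n/2}}-\sum_je^{-t\lambda_j}=\int_0^\infty e^{-u}R(u/t)\,du .
$$
Lapidus [L1] proved that $R(\lambda)=O(\lambda^{d/2})$ if the boundary has finite upper Minkowski content in dimension $d>n-1$. For self-similar boundaries he conjectured [L2] that $R(\lambda)$ behaves as $\Phi(\ln\lambda)\lambda^{d/2}$. The coefficient $\Phi$ should be positive, periodic in the arithmetic case, and constant otherwise.

Such formulas are known on the line [LP1], and for special sets whose spectrum can be analysed piece by piece [FV, LV, MV]. The coefficient is not a function of the Minkowski content alone [LP2]. For snowflake domains, asymptotics are known for the heat equation [FLV, BH]. To our knowledge, the second term of $N(\lambda)$ has not been found for the snowflake or for the dragon tile.

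Since the coefficient may have jumps, we specify the mode of convergence. Throughout,
$$h(\lambda)=\lambda^{d/2}\ln^q(e+\lambda),\qquad q\ge0 .$$

**Definition 2.** A bounded periodic function $\Phi$ is a *profile* of $R$ if it has one-sided limits everywhere and, for every $\eta>0$ and all sufficiently large $\lambda$,
$$
\inf_{|\tau-\ln\lambda|\le\eta}\Phi(\tau)-\eta\ \le\ \frac{R(\lambda)}{h(\lambda)}\ \le\ \sup_{|\tau-\ln\lambda|\le\eta}\Phi(\tau)+\eta .
$$

A profile has at most countably many jumps. If $\omega$ is its period, then $R/h\to\Phi(\tau)$ along $\lambda=e^{\tau+j\omega}$, $j\to\infty$, for every continuity point $\tau$. If $\Phi$ is continuous, then $R(\lambda)=(\Phi(\ln\lambda)+o(1))h(\lambda)$.

In Section 2 we show that for $d>n-1$ the asymptotics of $Z$ determine those of $R$ (Theorem 1). In Section 3 we prove that an obstacle of dimension greater than $n-1$ removes many more eigenvalues than a smooth wall does, at every high energy. In Section 4 this gives $R(\lambda)\ge c\,h(\lambda)$ for tiling domains (Theorem 2), which strengthens Pólya's inequality $R\ge0$ [Po]. Section 5 contains the main result, Theorem 3: every attractor with an isotropic dilation matrix and with $\mathbf s<1$ has a strictly positive profile. Examples are given in Section 6, and snowflakes are treated in Section 7 (Theorem 4). We do not prove that the profile is continuous for connected domains, and we do not treat anisotropic dilations.

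We write $\mathcal B(x,\delta)$ for a ball, and $C,c$ for positive constants that may change from line to line. The relation $f\asymp g$ means $cg\le f\le Cg$. For a quadratic form or a self-adjoint operator, $\operatorname{neg}$ is the largest dimension of a subspace on which it is negative definite. The Schatten norms are $\|\cdot\|_p$. The Dirichlet heat kernel of $\Omega$ on the diagonal is $k_\Omega(t,x)$, and $k_0(t)=(4\pi t)^{-n/2}$.

## 2. The heat trace and the counting function

In this section the only assumption on $\Omega$ is
$$
|(\partial\Omega)_\varepsilon|\le C\varepsilon^n h(\varepsilon^{-2})\quad(0<\varepsilon\le1),\qquad n-1<d<n. \tag{1}
$$

**Theorem 1.** *Let (1) hold. Suppose that $Z(t)=\bigl(\Psi(\ln\frac1t)+o(1)\bigr)h(1/t)$ as $t\to0$, where $\Psi$ is periodic. Then $R$ has a profile $\Phi$ with the same period, and*
$$
\Psi(\tau)=\int_0^\infty e^{-u}u^{d/2}\,\Phi(\tau+\ln u)\,du. \tag{2}
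$$
*If $\Psi$ is constant, then $R(\lambda)=\bigl(\Psi/\Gamma(1+d/2)+o(1)\bigr)h(\lambda)$.*

We combine a local Weyl law with a Tauberian argument. Frank and Larson [FL] used these ingredients for Riesz means of positive order on Lipschitz domains. For $d>n-1$ no averaging is needed, because of the following one-sided estimate. Put $\gamma=d-n+1$.

**Lemma 1.** *Under (1), $|R(\lambda)|\le Ch(\lambda)$ for all $\lambda>0$, and*
$$R(e^\varepsilon\lambda)-R(\lambda)\le C\varepsilon^\gamma h(\lambda)\qquad(\lambda\ge1,\ 0<\varepsilon\le1).$$

*Proof.* Let $E(x,\lambda)=\sum_{\lambda_j<\lambda}|\varphi_j(x)|^2$, where $\varphi_j$ are orthonormal eigenfunctions, and let $\delta(x)=\operatorname{dist}(x,\partial\Omega)$. Then
$$
|E(x,\lambda)-\kappa\lambda^{n/2}|\le C\lambda^{n/2}\min\Bigl\{1,\frac1{\delta(x)\sqrt\lambda}\Bigr\}. \tag{3}
$$
The first bound follows from $E(x,\lambda)\le e\,k_\Omega(1/\lambda,x)\le e\,k_0(1/\lambda)$. The second is the local Weyl law, which holds in every open set [S, Section 3]. The first bound already gives $|R|\le Ch$ for $\lambda\le1$.

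Let $\lambda\ge1$, $T\ge1$ and $\Omega_T=\{x\in\Omega:\delta(x)<T/\sqrt\lambda\}$. By (1),
$$|\Omega_T|\le CT^{1-\gamma}\lambda^{-n/2}h(\lambda).$$
Summing (3) over the layers $\Omega_{2^{i+1}T}\setminus\Omega_{2^iT}$, we obtain for $\lambda\le\lambda'\le e\lambda$
$$
\int_{\Omega\setminus\Omega_T}|E(x,\lambda')-\kappa\lambda'^{\,n/2}|\,dx\le CT^{-\gamma}h(\lambda).
$$
Taking $T=1$ gives $|R|\le Ch$. On $\Omega_T$ we use only that $E(x,\cdot)$ is nondecreasing. This yields
$$R(e^\varepsilon\lambda)-R(\lambda)\le C(\varepsilon T^{1-\gamma}+T^{-\gamma})h(\lambda),$$
and we take $T=1/\varepsilon$. $\square$

*Proof of Theorem 1.* By Lemma 1, the function $f(\tau)=R(e^\tau)/h(e^\tau)$ is bounded and
$$
f(\tau+\varepsilon)\le f(\tau)+C\varepsilon^\gamma\qquad(\tau\ge0,\ 0<\varepsilon\le1). \tag{4}
$$
Let $\omega$ be a period of $\Psi$. Let $\Phi$ be a weak-* limit in $L_\infty(\mathbb R)$ of a subsequence of $f(\cdot+j\omega)$, $j\to\infty$. We have
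$$
\frac{Z(1/\lambda)}{h(\lambda)}=\int_0^\infty e^{-u}\,\frac{h(u\lambda)}{h(\lambda)}\,f(\ln\lambda+\ln u)\,du .
$$
The ratio $h(u\lambda)/h(\lambda)$ tends to $u^{d/2}$ and is at most $Cu^{d/2}\ln^q(e+u)$. Hence $\Phi$ satisfies (2).

Equation (2) prescribes the Laplace transform of $u^{d/2}\Phi(\ln u)$, so it determines $\Phi$ almost everywhere. Therefore the whole sequence converges, $\Phi$ has period $\omega$, and $\Phi$ is constant if $\Psi$ is.

Inequality (4) passes to pairs of Lebesgue points of $\Phi$. Hence $\Phi$, restricted to its Lebesgue points, has one-sided limits everywhere. We redefine $\Phi$ as its right limit. Finally, (4) gives
$$
\frac1\varepsilon\int_\tau^{\tau+\varepsilon}f-C\varepsilon^\gamma\ \le\ f(\tau)\ \le\ \frac1\varepsilon\int_{\tau-\varepsilon}^{\tau}f+C\varepsilon^\gamma .
$$
For fixed $\varepsilon$, these averages differ from those of $\Phi$ by $o(1)$ as $\tau\to\infty$. Thus $\Phi$ is a profile. $\square$

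**Remark 1.** By (2), the mean of $\Psi$ is $\Gamma(1+d/2)$ times the mean of $\Phi$. Positivity of $\Phi$ at each point does not follow from (2). The next two sections establish it for tiles.

## 3. The effect of a fractal obstacle

Fix $\beta\in(n-1,n)$ and $C_0>0$. We call a probability measure $\sigma$ *admissible* if $\sigma(\mathcal B(x,\delta))\le C_0\delta^\beta$ for all $x$ and $\delta$.

**Proposition 1.** *For every $\Lambda>0$ there is $\mu_0$ with the following property. Let $\mu\ge\mu_0$ and let $\sigma$ be an admissible measure on the cube $I=[0,\pi]^n$. Consider the form $\int_I(|\nabla u|^2-\mu^2|u|^2)$ on the smooth functions on $I$ that vanish on $\operatorname{supp}\sigma$. Then*
$$\operatorname{neg}\le\kappa\pi^n\mu^n-\Lambda\mu^{n-1}.$$

The constant $\Lambda$ is arbitrary, so the gain can beat the error of any subdivision into cubes. In the proof we replace the obstacle by the potential $t\sigma$, and then by a smooth potential.

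We extend functions evenly in each variable to the torus $\mathbb T=\mathbb R^n/2\pi\mathbb Z^n$, with normalised Lebesgue measure. We replace $\sigma$ by the average of its reflections, which changes $C_0$ by a bounded factor. Put $e_k=e^{ik\cdot x}$ and
$$L=(-\Delta-\mu^2)/\mu,\qquad Le_k=L_ke_k,\qquad L_k=(|k|^2-\mu^2)/\mu .$$
Negative indices are taken in the space of even functions. There the eigenfunctions of $L$ are indexed by $k\in\mathbb Z_+^n$, where $\mathbb Z_+=\{0,1,\dots\}$. All estimates below are uniform in $\sigma$.

### 3.1 Smooth potentials

The next lemma uses one step of the gauge transform method; see, for example, [PS].

**Lemma 2.** *Let $V=\sum_{|l|_\infty\le K}v_le_l$ be real and even in each variable, with $|v_l|\le t$. If $\mu\ge\mu_0(K,t)$, then*
$$\operatorname{neg}(L+V)\le\#\{k\in\mathbb Z_+^n:L_k<1-v_0\}+\mu^{n-1}.$$

*Proof.* Consider symbols $b(l,\xi)$, $|l|_\infty\le K$, that are bounded and Lipschitz in $\xi$. Put
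$$\operatorname{Op}(b)e_k=\sum_l b\Bigl(l,\frac{k+l/2}{\mu}\Bigr)e_{k+l}.$$
The commutator of two such operators has norm $O(1/\mu)$. Moreover, $[L,\operatorname{Op}(b)]=\operatorname{Op}(2(l\cdot\xi)\,b)$.

Let $\chi:\mathbb R\to[0,1]$ be even and Lipschitz, equal to $0$ on $[-\varepsilon,\varepsilon]$ and to $1$ outside $[-2\varepsilon,2\varepsilon]$. Define three operators by the following symbols for $l\ne0$, and by zero for $l=0$:
$$
Y=\operatorname{Op}\Bigl(\frac{v_l\chi(l\cdot\xi)}{2\,l\cdot\xi}\Bigr),\qquad V_1=\operatorname{Op}\bigl(v_l\chi(l\cdot\xi)\bigr),\qquad V_2=\operatorname{Op}\bigl(v_l(1-\chi(l\cdot\xi))\bigr).
$$
Then $V=v_0+V_1+V_2$ and $[L,Y]=V_1$. The operator $Y$ is bounded, skew-adjoint, and commutes with the reflections. Since $[Y,V_1]$ and $[Y,V]$ are $O(1/\mu)$,
$$e^Y(L+V)e^{-Y}=L+v_0+V_2+O(1/\mu).$$

Let $\Pi$ be the projection onto those $e_k$ for which $|l\cdot k|\le3\varepsilon\mu$ for some $0<|l|_\infty\le K$. For large $\mu$ we have $V_2=\Pi V_2\Pi\ge-C_1\Pi$, where $C_1=(2K+1)^nt$. Hence
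$$\operatorname{neg}(L+V)\le\operatorname{neg}(L+v_0-1-C_1\Pi).$$
Besides the $k$ with $L_k<1-v_0$, the right side counts only indices in the range of $\Pi$ with $|L_k|\le C_1+t+1$. These lie in a spherical shell of bounded thickness and in one of finitely many strips of width $O(\varepsilon\mu)$. For large $\mu$ their number is at most $C(K,t)\,\varepsilon\mu^{n-1}$. We choose $\varepsilon$ so that this is at most $\mu^{n-1}$. $\square$

### 3.2 Smoothing the measure

We use the following known estimate. Let $\sigma$ be a positive measure on $\mathbb R^n$ with bounded support and $\sigma(\mathcal B(x,\delta))\le C\delta^\beta$, where $\beta>n-1$. Then, for some $\theta=\theta(n,\beta)>0$,
$$
\int_{S^{n-1}}|\widehat\sigma(s\omega)|^2d\omega\le C' s^{-(n-1)/2-\theta}\qquad(s\ge1). \tag{5}
$$
The constant $C'$ depends only on $n$, $\beta$, $C$ and the diameter of the support. Indeed, for $n=2$ every decay exponent below $\beta/2$ is valid by Wolff's theorem [W]. For $n\ge3$ every exponent below $\beta-1$ is valid [Sj], and $\beta-1>(n-1)/2$.

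**Lemma 3.** *For two such measures $\sigma_1,\sigma_2$ and a function $a\in C_c^\infty(0,\infty)$,*
$$\iint a(|x-y|)\,e^{is|x-y|}\,d\sigma_1(x)\,d\sigma_2(y)=O(s^{-\theta})\qquad(s\to\infty).$$

*Proof.* Use polar coordinates and the asymptotic expansion of the Fourier transform of the spherical measure, and integrate by parts in the radius. This shows that the Fourier transform of $a(|z|)e^{is|z|}$ is
$$O\bigl(s^{-(n-1)/2}(1+||\xi|-s|)^{-p}\bigr)$$
for every $p$. Now apply Parseval's identity, the Cauchy–Schwarz inequality on spheres, and (5). $\square$

Let $\mathcal E$ be the space of even trigonometric polynomials with frequencies $|k|\le2\mu$. Let $\widetilde L$ be the diagonal operator on $\mathcal E$ with entries $\widetilde L_k=L_k$ if $|L_k|\ge1$, and $\widetilde L_k=-1$ otherwise. Thus $L-2\le\widetilde L\le L$. For a real even measure $\nu$, let $B_\nu$ be the operator on $\mathcal E$ with the quadratic form
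$$v\mapsto\int\bigl||\widetilde L|^{-1/2}v\bigr|^2d\nu .$$

Let $W$ be the Fejér mean of $\sigma$ of degree $K$. It is a nonnegative even trigonometric polynomial with mean $1$. As a measure, it satisfies the same growth bound as $\sigma$.

**Lemma 4.** *We have $\|B_\sigma\|_2^2+\|B_W\|_2^2\le C\mu^{n-1}$, with $C$ independent of $K$. For every $\eta>0$ there are $K$ and $\mu_0$ such that $\|B_\sigma-B_W\|_2^2\le\eta\mu^{n-1}$ for $\mu\ge\mu_0$.*

*Proof.* Take a smooth radial function $\psi$ supported in the unit ball, with $\widehat\psi\ge0$ everywhere and $\widehat\psi\ge1$ on $\mathcal B(0,2)$. Put
$$
g(z)=\mu^{n-1}\int_{S^{n-1}}e^{i\mu\omega\cdot z}d\omega\ \cdot\sum_{1\le2^i\le2\mu}\psi(2^iz).
$$
The Fourier transform of the $i$th summand is a constant multiple of
$$2^{-in}\int_{|\zeta|=\mu}\widehat\psi\bigl(2^{-i}(\xi-\zeta)\bigr)\,d\zeta .$$
It is nonnegative, and it is at least $c2^{-i}$ when $||\xi|-\mu|\le2^i$. Since $|\widetilde L_k|\ge\max\{1,||k|-\mu|\}$, we get $|\widetilde L_k|^{-1}\le C\widehat g(k)$ for $|k|\le2\mu$. Consequently,
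$$
\|B_\nu\|_2^2\le C\sum_{k,k'}\widehat g(k)\widehat g(k')|\widehat\nu(k-k')|^2=C'\iint_{\mathbb T\times\mathbb T}g(x-y)^2\,d\nu(x)\,d\nu(y). \tag{6}
$$
The function $g$ vanishes outside the unit ball, and
$$g(z)^2\le C\mu^{n-1}|z|^{1-n}\ln^2(2/|z|).$$
As $\beta>n-1$, this proves the first assertion.

Now let $\nu=\sigma-W$. Split the integral in (6) by a smooth radial cutoff that changes between $|z|=\delta$ and $|z|=2\delta$. The inner part is at most $C\mu^{n-1}\delta^{\beta-n+1}\ln^2(1/\delta)$. For large $\mu$, the kernel of the outer part has the form
$$
\mu^{n-1}\Bigl(a(|z|)+a(|z|)\cos(2\mu|z|-\phi)+O_\delta(1/\mu)\Bigr),
$$
where $a\in C_c^\infty(0,\infty)$ and $\phi$ do not depend on $\mu$.

The first kernel in brackets is a fixed Lipschitz function. Its integral against $\nu\times\nu$ tends to zero as $K\to\infty$, uniformly in $\sigma$. The integral of the second tends to zero as $\mu\to\infty$, by Lemma 3 applied to bounded portions of the periodic measures $\sigma$ and $W$. It remains to choose $\delta$, then $K$, and then $\mu_0$. $\square$

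### 3.3 Proof of Proposition 1

Fix $t>0$, to be chosen at the end in terms of $\Lambda$ and $n$.

*Step 1: from the obstacle to the potential $t\sigma$.* Let $f$ be a trigonometric polynomial with frequencies $|k|\le s$, where $s\ge1$. It is reproduced by convolution with a kernel bounded by $Cs^n(1+s|z|)^{-n-1}$. Hence $\int|f|^2d\sigma\le Cs^{n-\beta}\|f\|^2$. Summing over dyadic blocks gives
$$\int|w|^2d\sigma\le C\mu^{n-\beta-2}\|\nabla w\|^2$$
for polynomials $w$ with frequencies $|k|>2\mu$. By Fejér summation, this extends to Lipschitz functions with such frequencies. For these $w$ and large $\mu$,
$$
\langle Lw,w\rangle\ge\frac{3}{4\mu}\|\nabla w\|^2\ge c\mu^{\beta-n+1}\int|w|^2d\sigma\ge t\int|w|^2d\sigma .
$$

Let $u$ vanish on $\operatorname{supp}\sigma$. Write $u=v+w$ with $v\in\mathcal E$ and $w$ as above. Then $w=-v$ on $\operatorname{supp}\sigma$, so
$$\langle Lu,u\rangle\ge\langle\widetilde Lv,v\rangle+t\int|v|^2d\sigma .$$
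Put $J=\operatorname{sign}\widetilde L$. The form on the right is congruent to $J+tB_\sigma$. Therefore the index in Proposition 1 is at most $\operatorname{neg}(J+tB_\sigma)$.

*Step 2: from $\sigma$ to $W$.* For $B\ge0$, compute the negative index of
$$\begin{pmatrix}J&B^{1/2}\\B^{1/2}&-1/t\end{pmatrix}$$
by each of its two Schur complements. This gives the Birman–Schwinger identity
$$
\operatorname{neg}(J+tB)=\operatorname{neg}J-\#\{\text{eigenvalues of }B^{1/2}JB^{1/2}\text{ that are }\le-1/t\}.
$$
Put $X=B_\sigma^{1/2}JB_\sigma^{1/2}$ and $X'=B_W^{1/2}JB_W^{1/2}$. The operator $X'-X$ has at most $t^2\|X-X'\|_2^2$ eigenvalues below $-1/t$. By the minimax principle,
$$
\operatorname{neg}(J+tB_\sigma)\le\operatorname{neg}\bigl(J+\tfrac t2B_W\bigr)+t^2\|X-X'\|_2^2 .
$$
For nonnegative matrices one has $\|B^{1/2}-B'^{1/2}\|_4\le\|B-B'\|_2^{1/2}$ [A]. Hölder's inequality then gives
$$
\|X-X'\|_2\le\|B_\sigma-B_W\|_2^{1/2}\bigl(\|B_\sigma\|_2^{1/2}+\|B_W\|_2^{1/2}\bigr).
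$$
By Lemma 4, we can choose $K$ so that $t^2\|X-X'\|_2^2\le\mu^{n-1}$ for large $\mu$.

*Step 3: counting.* We have $\operatorname{neg}(J+\frac t2B_W)\le\operatorname{neg}(L-2+\frac t2W)$. Apply Lemma 2 with $v_0=t/2-2$. The index in Proposition 1 is thus at most
$$
\#\{k\in\mathbb Z_+^n:|k|^2<\mu^2-(t/2-3)\mu\}+2\mu^{n-1}\le\kappa\pi^n\Bigl(\mu-\frac{t-6}{4}+\sqrt n\Bigr)^n+2\mu^{n-1}.
$$
If $t$ is large enough, this is at most $\kappa\pi^n\mu^n-\Lambda\mu^{n-1}$ for all large $\mu$. $\square$

## 4. Pólya's inequality with a second term

We say that $\Omega$ *tiles* if disjoint congruent copies of $\Omega$ cover $\mathbb R^n$ up to a null set.

We call $\partial\Omega$ *thick* if there is $\beta>n-1$ with the following property. For every small $\varepsilon$ there are at least $c\,h(\varepsilon^{-2})$ points $x$, at mutual distances at least $\varepsilon$, and probability measures $\sigma_x$ on $\partial\Omega\cap\mathcal B(x,\varepsilon)$, such that
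$$\sigma_x(\mathcal B(y,\delta))\le C(\delta/\varepsilon)^\beta\quad\text{for all }y,\delta .$$
For example, an Ahlfors regular boundary of dimension $d\in(n-1,n)$ is thick and satisfies (1), with $q=0$.

**Theorem 2.** *Suppose that $\Omega$ tiles, satisfies (1), and has a thick boundary. Then, for all sufficiently large $\lambda$,*
$$
\kappa|\Omega|\lambda^{n/2}-Ch(\lambda)\ \le\ N(\lambda)\ \le\ \kappa|\Omega|\lambda^{n/2}-c\,h(\lambda).
$$

*Proof.* The left inequality is in Lemma 1. For the right one, fix a large number $\mu$, to be chosen below, and put $\varepsilon=\pi\mu/\sqrt\lambda$. The constants $c_1,C_1$ below do not depend on $\mu$ or $\lambda$.

Take a cube $Q$ of side $2^j\varepsilon$. Let $H$ be the number of copies of $\Omega$ in the tiling that lie in $Q$, and let $\Sigma$ be the union of their boundaries. Then $H|\Omega|/|Q|\to1$ as $j\to\infty$. The form $\int(|\nabla u|^2-\lambda|u|^2)$ is negative definite on a space of dimension $HN(\lambda)$, consisting of smooth functions that vanish on $\Sigma$.

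Subdivide $Q$ dyadically, and stop at cubes that miss $\Sigma$ or have side $\varepsilon$. Then $HN(\lambda)$ is at most the sum, over the final cubes, of the negative indices of the form on smooth functions vanishing on $\Sigma$.

For a cube of side $\delta\ge\varepsilon$, the explicit Neumann spectrum bounds this index by
$$\kappa\delta^n\lambda^{n/2}+C(\delta\sqrt\lambda)^{n-1}.$$
By (1), there are at most $CHh(\delta^{-2})$ final cubes of side $\delta\le1$. There are at most $|Q|\delta^{-n}$ of side $\delta>1$. Since $d>n-1$, the sum of the error terms is dominated by the smallest scale. It is at most
$$C_1H\,h(\varepsilon^{-2})\,\mu^{n-1}.$$

Each measure $\sigma_x$, on each copy of $\Omega$, gives mass at least $4^{-n}$ to some closed final cube of side $\varepsilon$. A cube arises in this way boundedly many times, because the points $x$ are separated and boundedly many copies meet any unit ball. We thus obtain at least $c_1Hh(\varepsilon^{-2})$ distinct cubes. After rescaling to $I$, each of them carries an admissible measure supported on $\Sigma$, with fixed $\beta$ and $C_0$. We may assume $\beta<n$.

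Choose $\Lambda=(C_1+1)/c_1$, and let $\mu$ be the number $\mu_0$ of Proposition 1. On each of these cubes, the index is at most $\kappa\varepsilon^n\lambda^{n/2}-\Lambda\mu^{n-1}$. Hence
$$HN(\lambda)\le\kappa|Q|\lambda^{n/2}-H\,h(\varepsilon^{-2})\,\mu^{n-1}.$$
Divide by $H$ and let $j\to\infty$. Since $\mu$ is fixed, $h(\varepsilon^{-2})\asymp h(\lambda)$, and the theorem follows. $\square$

## 5. The spectrum of self-affine attractors

Let $M$ be an expanding integer matrix, and let $D\ni0$ be a complete set of residues of $\mathbb Z^n$ modulo $M\mathbb Z^n$. The *attractor* is
$$G=\Bigl\{\sum_{i\ge1}M^{-i}a_i:\ a_i\in D\Bigr\}.$$
It satisfies $MG=G+D$, with overlaps of measure zero. It is the closure of its interior, $|\partial G|=0$, and its translates tile $\mathbb R^n$ [LW].

We assume that $M$ is *isotropic*. This means that, in a suitable Euclidean metric, $M$ is $r>1$ times an orthogonal map. We use this metric and put $\Omega=\operatorname{int}G$.

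**Theorem 3.** *Let $G$ be an attractor with an isotropic dilation matrix and with surface dimension $d>n-1$. There is an integer $q\ge0$ such that*
$$|G_\varepsilon\setminus G|\asymp\varepsilon^{n-d}\ln^q\frac1\varepsilon\quad(\varepsilon\to0),\qquad R(\lambda)\asymp\lambda^{d/2}\ln^q\lambda\quad(\lambda\to\infty).$$
*Moreover, $R$ has a profile $\Phi$ with $\inf\Phi>0$. Its period is an integer multiple of $2\ln r$.*

We describe the boundary by a finite automaton, as is customary in computing its dimension [SW, DKV, Pr]. A *pattern* is a set $P\ni0$ of lattice points in the ball $\mathcal B=\mathcal B(0,\operatorname{diam}G+2)$. Put
$$\Omega_P=\operatorname{int}(G+P),\qquad P^a=(MP+D-a)\cap\mathcal B\quad(a\in D).$$
Translates of $G$ by vectors outside $\mathcal B$ miss the unit neighbourhood $G_1$. Therefore
$$
M\Omega_P-a\ \text{ and }\ \Omega_{P^a}\ \text{ coincide in }G_1. \tag{7}
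$$

Call $P$ a *boundary pattern* if $G$ meets $\partial\Omega_P$. Otherwise $G\subset\Omega_P$, and then $G\subset\Omega_{P^a}$ for all $a$. Consider the boundary patterns reachable from $P_0=\{0\}$. Let $A$ be the matrix whose entry $(P,P')$ counts the digits $a$ with $P^a=P'$.

A word $a_1\dots a_j$ defines a *cell of level $j$*, namely $M^{-j}G+\sum_iM^{-i}a_i$. It also defines a pattern, obtained from $P_0$ by these digits. By (7), the pattern describes the rescaled set $\Omega$ near the cell. In particular, the number $b_j$ of cells of level $j$ meeting $\partial G$ is the sum of row $P_0$ of $A^j$.

Let $\rho\ge1$ be the spectral radius of $A$. Since $A$ is nonnegative, its eigenvalues of modulus $\rho$ are $\rho$ times roots of unity. Let $p$ be a common order of these roots, and let $q+1$ be the largest size of the corresponding Jordan blocks. All the patterns considered are reachable from $P_0$. Hence
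$$
b_j\asymp\|A^j\|\asymp\rho^jj^q,\qquad\text{and}\qquad \frac{A^j}{\rho^jj^q}\ \text{ converges along multiples of }p. \tag{8}
$$

**Lemma 5.** *We have $\rho=r^d$ and $d<n$. Both $|G_\varepsilon\setminus G|$ and $|(\partial G)_\varepsilon|$ are $\asymp\varepsilon^nh(\varepsilon^{-2})$. If $d>n-1$, then $\partial G$ is thick.*

*Proof.* Let $\varepsilon\asymp r^{-j}$. The $b_j$ boundary cells cover $\partial G$, so $|(\partial G)_\varepsilon|\le Cb_j\varepsilon^n$.

For each boundary pattern $P$, the set $G_1\setminus(G+P)$ contains a ball. Choose $j$ with $r^{-j}\le\varepsilon$. The rescaled copies of these balls lie in $G_\varepsilon\setminus G$ and have bounded overlap. Thus $|G_\varepsilon\setminus G|\ge cb_j\varepsilon^n$. Together with (8), this proves the volume estimates and $\rho=r^d$. Since $|\partial G|=0$, we have $b_jr^{-jn}\to0$, so $d<n$.

Consider a strongly connected component of the graph of $A$ with spectral radius $\rho$. Let $u>0$ be its Perron vector, and let $P$ belong to the component. There is a probability measure on the infinite words that lead from $P$ and stay in the component. It gives mass $\rho^{-j}u_{P'}/u_P$ to a prefix of length $j$ ending at $P'$.

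The image of this measure under $(a_i)\mapsto\sum M^{-i}a_i$ is supported on $G\cap\partial\Omega_P$. A ball of radius $r^{-j}$ meets boundedly many cells of level $j$, so its mass is at most $C\rho^{-j}=Cr^{-jd}$. Thus every ball of radius $\delta$ has mass at most $C\delta^d$.

Call a pattern *major* if such a component is reachable from it. By rescaling, every major pattern has a measure of the same kind. The remaining patterns lead only to one another, and their block of $A$ has spectral radius less than $\rho$. So the major block has the same Jordan structure as $A$ at the eigenvalues of modulus $\rho$.

As in (8), the number of cells of level $j$ with major patterns is therefore $\asymp\rho^jj^q$. A fixed proportion of them can be chosen well separated. This proves thickness, with $\beta=d$. $\square$

The ratio $k_\Omega(t,x)/k_0(t)$ is the probability that a Brownian bridge from $x$ to $x$ stays in $\Omega$. Hence, if two open sets coincide in $\mathcal B(x,\delta)$, then
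$$
|k_\Omega(t,x)-k_{\Omega'}(t,x)|\le Ct^{-n/2}e^{-c\delta^2/t}. \tag{9}
$$

*Proof of Theorem 3.* Lemma 5 and Theorem 2 give the two order estimates. To find the profile, put
$$z_P(t)=\int_G\bigl(k_0(t)-k_{\Omega_P}(t,x)\bigr)\,dx .$$
Then $Z=z_{P_0}$. If $P$ is not a boundary pattern, (9) shows that $z_P(t)$ decays faster than any power of $t$ as $t\to0$.

Let $z$ be the vector of the $z_P$ over our boundary patterns. Rescaling by $M$ and applying (7) and (9), we obtain
$$z(t)=Az(r^2t)+y(t),$$
where $y$ is bounded on bounded intervals and decays faster than any power of $t$ as $t\to0$. Therefore
$$
z(r^{-2j}s)=A^jz(s)+\sum_{i=1}^jA^{j-i}\,y(r^{-2i}s).
$$
Divide by $\rho^jj^q$ and let $j\to\infty$ along multiples of $p$. By (8) and dominated convergence, the quotient converges uniformly in $s\in[1,r^{2p}]$. Also,
$$h(r^{2j}/s)\sim\rho^j(2j\ln r)^qs^{-d/2}.$$
Hence $Z(t)=(\Psi(\ln\frac1t)+o(1))h(1/t)$, where $\Psi$ has period $2p\ln r$. Theorem 1 provides a profile $\Phi$. Since $R\ge ch$ for large $\lambda$, we have $\Phi\ge c$. $\square$

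**Corollary 1.** *For these attractors, the surface dimension is determined by the Dirichlet spectrum:*
$$d=2\lim_{\lambda\to\infty}\frac{\ln R(\lambda)}{\ln\lambda}.$$

**Remark 2.** The hypotheses of Theorem 2 are affinely invariant when the tiling is by translations. So the estimate $R\asymp h$ and Corollary 1 hold in every Euclidean metric.

## 6. Examples

**Example 1.** The surface dimensions below were computed in [Pr]. By Theorem 3, each of these plane tiles satisfies
$$N(\lambda)=\frac{|G|}{4\pi}\lambda-R(\lambda),\qquad R(\lambda)>0\ \text{ for large }\lambda,\qquad R(\lambda)=\lambda^{d/2+o(1)},$$
and $R$ has a positive periodic profile.

| Tile | $d$ | Exponent $d/2$ |
|---|---|---|
| Dragon (twindragon) | $1.5236\ldots$ | $0.7618\ldots$ |
| Bear (tame twindragon) | $1.2107\ldots$ | $0.6053\ldots$ |
| Quasi-Sierpinski tile | $1.5849\ldots$ | $0.7924\ldots$ |

The jumps allowed in Definition 2 have a simple source. Suppose that, along a sequence $\lambda\to\infty$, the set $\Omega$ has at least $c\,h(\lambda)$ components with first eigenvalue $\lambda$. Then $N$ jumps by that amount, and $\Phi$ is discontinuous. We expect no jumps in the connected case.

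**Conjecture 1.** *If the interior of the attractor in Theorem 3 is connected, then $\Phi$ is continuous.*

## 7. Application to snowflakes

Fix $0<a\le1/3$ and put $b=(1-a)/2$. On the middle part, of relative length $a$, of each side of a unit equilateral triangle, erect an equilateral triangle pointing outwards. Repeat this on all sides of the resulting polygon, and continue indefinitely. Let $\Omega$ be the union of the interiors of these polygons. For $a=1/3$ it is the von Koch snowflake.

Define $d\in(1,2)$ by $2a^d+2b^d=1$, and take $h(\lambda)=\lambda^{d/2}$.

**Theorem 4.** *If $\ln a/\ln b$ is irrational, then there is $c>0$ such that*
$$N(\lambda)=\frac{|\Omega|}{4\pi}\lambda-c\,\lambda^{d/2}+o(\lambda^{d/2}).$$
*If $\ln a/\ln b$ is rational, then $R$ has a periodic profile with positive mean. For the von Koch snowflake, $\ln9$ is a period.*

The heat asymptotics are obtained by a renewal argument, as in [FLV, BH]. We include it because we need the trace and not the heat content.

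*Proof.* Let $\mathcal K$ be the limit curve built over $[0,1]$. It is the union of four pieces $\psi_i(\mathcal K)$, where $\psi_i$ are orientation-preserving similarities with ratios $r_i=b,a,a,b$. It lies in the triangle $\mathcal T$ with vertices $(0,0)$, $(1,0)$, $(1/2,a\sqrt3/2)$. Since $a\le1/3$, the triangles $\psi_i(\mathcal T)$ lie in $\mathcal T$. They meet one another only at the junctions of consecutive pieces, and at positive angles.

*Size of the boundary.* Subdivide $\partial\Omega$ until the pieces have ratio at most $\varepsilon$. This gives $\asymp\varepsilon^{-d}$ pieces of size $\asymp\varepsilon$, so (1) holds. The triangles erected on their middle parts have disjoint interiors and lie in $\Omega$. Hence the part of $\Omega$ within distance $\varepsilon$ of the boundary has area at least $c\varepsilon^{2-d}$.

Let $x\in\Omega$ lie within $\sqrt t$ of $\partial\Omega$, with $t$ small. With probability at least $c$, the Brownian bridge from $x$ makes a loop in $\mathcal B(x,2\sqrt t)$ around $\mathcal B(x,\sqrt t)$. Such a loop meets the connected set $\partial\Omega$. Therefore
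$$Z(t)\ge c\,t^{-d/2}\quad\text{for small }t. \tag{10}$$

*The renewal equation.* Extend $\mathcal K$ by the horizontal rays from its endpoints, and let $U$ be the region below the resulting curve. Put
$$z(t)=\int_{U\cap\mathcal B(0,2)}\bigl(k_0(t)-k_U(t,x)\bigr)\,dx,\qquad\eta=\sqrt t\,\ln\frac1t .$$
By (9), points farther than $\eta$ from $\partial U$ contribute less than any power of $t$. Points within $C\eta$ of the rays or of the junctions contribute $O(\eta/t)$.

The angles at the junctions are positive. So, if $C$ is large, each remaining point $x$ is within $\eta$ of exactly one piece $\psi_i(\mathcal K)$, and $U$ coincides with $\psi_i(U)$ in $\mathcal B(x,\eta)$. The same reasoning applies to the three sides of $\Omega$. By (9) and rescaling,
$$
z(t)=\sum_{i=1}^4z(t/r_i^2)+O\bigl(t^{-1/2}\ln\tfrac1t\bigr),\qquad Z(t)=3z(t)+O\bigl(t^{-1/2}\ln\tfrac1t\bigr).
$$

Thus $f(\tau)=e^{-d\tau/2}z(e^{-\tau})$ satisfies
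$$f(\tau)=\sum_ir_i^d\,f(\tau+2\ln r_i)+g(\tau),\qquad\sum_i r_i^d=1 .$$
The function $g$ is continuous. It decays exponentially at $+\infty$ because $d>1$. Both $f$ and $g$ decay exponentially at $-\infty$, because $0\le z(t)\le C/t$ and $d<2$.

By the renewal theorem [F, Section XI.1], [LV], $f$ tends to a constant at $+\infty$ if $\ln a/\ln b$ is irrational. Otherwise $f$ is a periodic function plus $o(1)$, and the period generates the group spanned by the numbers $2\ln r_i$. By (10), the limiting constant or function is positive. Theorem 1 and Remark 1 complete the proof. $\square$
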